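\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\pl}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}
\title[Rigidity for dispersing billiards]{Length and conjugacy rigidity for dispersing billiards in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study billiard tables obtained by removing disjoint convex bodies from a closed flat manifold of dimension $n\geq2$, or from a closed hyperbolic manifold of dimension $n\geq 3$. We show that the enriched marked length spectrum, which records periodic orbits together with closed curves gliding along the scatterers, determines the table up to isometry. This was known for planar Sinai billiards. The result follows from a sharp volume inequality in which the competing metric is arbitrary. We also prove that two marked dispersing billiards with bi-Lipschitz conjugate flows are isometric.
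\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d)$ be the Euclidean space $\R^n$ with $n\geq 2$, or the hyperbolic space $\HH^n$ with $n\geq3$. We ask whether the shape of a billiard table in a compact quotient of $X$ can be read from the lengths of its closed curves, or from its dynamics. A \emph{table} is given by a discrete, torsion-free, cocompact group $\Gamma$ of orientation preserving isometries of $X$, and a non-empty $\Gamma$-invariant family $(O_i)_{i\in I}$ of pairwise disjoint \emph{scatterers}, with finitely many $\Gamma$-orbits. Each scatterer is a compact convex set with non-empty interior. We set
\[
Q:=X\setminus\bigcup_{i\in I}O_i^\circ,\qquad D:=Q/\Gamma,
\]
and denote by $d_Q$ the intrinsic distance of $Q$. The table is \emph{dispersing} when each $\pl O_i$ is $C^3$ with positive definite second fundamental form. Dispersing tables in a flat torus are the Sinai billiards. We never assume that the horizon is finite.

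An \emph{itinerary} is a sequence $c=(i_0,\dots,i_p)$ in $I$, with $p\geq1$, such that $i_p=\gamma i_0$ for some (necessarily unique) $\gamma\in\Gamma$. It is \emph{reduced} if $p$ is even and $i_j\neq i_{j+1}$ for all $j$. Our data are the \emph{enriched spectrum} $\cL_Q$ and the \emph{transparent spectrum} $\ell_Q$,
\begin{align*}
\cL_Q(c)&:=\min\Big\{\sum_{j=0}^{p-1}d_Q(x_j,x_{j+1})\ \Big|\ x_j\in\pl O_{i_j},\ x_p=\gamma x_0\Big\},\\
\ell_Q(c)&:=\min\Big\{\sum_{j=0}^{p-1}d(y_j,y_{j+1})\ \Big|\ y_j\in O_{i_j},\ y_p=\gamma y_0\Big\}.
\end{align*}
The curves measured by $\cL_Q$ go around the scatterers in their way, while those measured by $\ell_Q$ pass through them. Thus $\ell_Q\leq\cL_Q$. If $c$ is the itinerary of a periodic billiard orbit, both numbers equal the length of that orbit (Lemma~\ref{l:orbit}). For $n\geq3$, the values of $\cL_Q$ on reduced itineraries belong to the ordinary marked length spectrum of the closed manifold obtained by doubling $D$ (Remark~\ref{r:double}).

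A \emph{marking} between two tables $Q$ and $Q'$ in $X$ is an isomorphism between their groups together with an equivariant bijection between their sets of labels. We use it to identify the groups and the labels, so that $\Gamma$ has two actions on $X$. A map is \emph{equivariant} if it intertwines them.

Our first result is the rigidity of either spectrum. It requires no smoothness and no strict convexity.

\begin{thm}\label{th1}
Let $Q$ and $Q'$ be two tables with a marking. Assume that $\cL_Q=\cL_{Q'}$ on reduced itineraries, or that $\ell_Q=\ell_{Q'}$ on reduced itineraries. Then there is an equivariant isometry $\Psi$ of $X$ such that $\Psi(O_i)=O'_i$ for all $i\in I$.
\end{thm}

Theorem~\ref{th1} is the equality case of a volume comparison. Given a smooth $\Gamma$-invariant Riemannian metric $g$ on $X$, let $d_g$ be the intrinsic distance of $(Q,g)$, and define $\cL_g$ as $\cL_Q$, with $d_g$ in place of $d_Q$. No condition is imposed on the curvature of $g$, nor on the convexity of the scatterers with respect to $g$.

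\begin{thm}\label{th2}
Let $Q$ and $Q'$ be two tables with a marking, and let $g$ be as above. If $\cL_g\geq \ell_{Q'}$ on reduced itineraries, then
\[
\Vol(D,g)\geq\Vol(D').
\]
If equality holds, there is a continuous equivariant map $P:Q\to Q'$ that sends each $\pl O_i$ into $\pl O'_i$ and restricts to a Riemannian isometry of $(Q^\circ,g)$ onto $Q'^\circ$.
\end{thm}

Our last theorem involves only the billiard motion. For a dispersing table, let $\nu$ be the unit normal to $\pl Q$ pointing into $Q$. The \emph{collision space} is the manifold with boundary
\[
M:=\big\{(x,v)\in SX\ \big|\ x\in\pl Q,\ \langle v,\nu(x)\rangle\geq0\big\},
\]
equipped with the metric induced by the Sasaki metric. Let $M_\reg$ be the set of points of $M^\circ$ whose forward ray meets another scatterer, and meets the first one transversally. On $M_\reg$ we have the \emph{collision map} $T$ and the \emph{flight time} $\tau$. The billiard flow $\varphi_t$ is the suspension of $T$ with roof function $\tau$. We say that the flows of $Q$ and $Q'$ are \emph{bi-Lipschitz conjugate} if there are a bi-Lipschitz homeomorphism $\phi:M\to M'$, equivariant under an isomorphism of the groups, and a $\Gamma$-invariant Lipschitz function $u:M\to\R$, such that $\phi(M_\reg)=M'_\reg$ and
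\begin{equation}\label{e:conj}
T'\circ\phi=\phi\circ T,\qquad \tau'\circ\phi=\tau+u\circ T-u\qquad\text{on }M_\reg.
\end{equation}
The conjugacy of the flows is then $\varphi_t(z)\mapsto\varphi'_{t-u(z)}(\phi(z))$. Since the components of $M$ correspond to the scatterers, $\phi$ induces a marking.

\begin{thm}\label{th3}
If the flows of two dispersing tables $Q$ and $Q'$ are bi-Lipschitz conjugate, then there is an equivariant isometry $\Psi$ of $X$ such that $\Psi(O_i)=O'_i$ for all $i\in I$.
\end{thm}

We now compare these theorems with earlier work. Burns and Katok \cite{BK} conjectured that a closed negatively curved manifold is determined by its marked length spectrum. For surfaces this is due to Otal \cite{Ot} and Croke \cite{Cr90}, and Guillarmou, Lefeuvre and Paternain \cite{GLP} extended it to Anosov surfaces. In higher dimension we mention the theorem of Hamenst\"adt \cite{Ha}, where one metric is locally symmetric, and the local theorem of Guillarmou and Lefeuvre \cite{GL}. Whether larger lengths force a larger volume is \cite[Question~6.8]{Cr04}. For surfaces it was answered by Croke and Dairbekov \cite{CD} and, with an arbitrary competitor, by Cossarini and Sabourau \cite{CS}.

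For billiards, B\'alint, De Simoi, Kaloshin and Leguil \cite{BDKL,DKL} studied open dispersing tables in the plane, and obtained rigidity under analyticity and symmetry assumptions. Noakes and Stoyanov \cite{NS} recovered a finite union of strictly convex bodies in $\R^n$ from travelling times measured from outside. The closest result to ours is due to Finamore and Leguil \cite{FL}, who introduced the enriched spectrum. They proved that it determines a dispersing table with finite horizon in the two-torus. Their proof adapts Otal's argument on angles between crossing geodesics, which is two-dimensional. To our knowledge, Theorems~\ref{th1}--\ref{th3} are the first results of their kind for billiards of dimension $n\geq3$. They are global, and neither table is assumed to be special. We stress that Theorem~\ref{th1}, like the theorem of \cite{FL}, uses itineraries that no billiard orbit follows. Whether these can be discarded is a separate question, raised in \cite{FL}, that we do not settle here.

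The main obstacle is the presence of glancing trajectories, near which the dynamics is singular and minimizing curves start to glide. Our approach to it has a parallel in the work of Guillarmou, Mazzucchelli and Tzou \cite{GMT} on manifolds with non-convex boundary. There, a geodesic is not stopped where it touches the boundary, but is prolonged through the complement, where nothing singular happens \cite[Sections~3.2 and~4.1]{GMT}. Here, prolonging trajectories through the scatterers replaces $\cL_{Q'}$ by $\ell_{Q'}$, which is the value of a convex problem. Convex problems of this type also underlie the gluing construction of Burago, Ferleger and Kononenko \cite{BFK}. We use the dual problem to extend the Busemann functions of $X$ to $(Q,g)$, in such a way that a reflection inequality holds on each scatterer. Averaging these extensions gives a map $P:Q\to X$ with Jacobian at most one. The averaging and the Jacobian estimate are those of Burago and Ivanov \cite{BI95,BI10,BI13} and of Besson, Courtois and Gallot \cite{BCG}. The new point is that the reflection inequality forces $P(\pl O_i)\subset O'_i$, although no identification of the two boundaries is given. For Theorem~\ref{th3} we follow \cite[Section~6.2]{GMT}: glancing segments are approximated by transversal ones, and then concatenated with gliding arcs.

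\section{Geometric preliminaries}

\subsection{Convex scatterers}
The family $(O_i)$ is locally finite, and the distance between distinct scatterers is bounded below by a positive constant. The stabilizer of a scatterer is finite, hence trivial, so $\Gamma$ acts freely on $I$. The interior $Q^\circ$ is connected and dense in $Q$. We choose points $a_i\in O_i^\circ$ with $a_{\gamma i}=\gamma a_i$. The radial projection from $a_i$ is a bi-Lipschitz map from $\pl O_i$ onto a sphere; in $\HH^n$ this is seen in the Klein model. Hence any $x,x'\in\pl O_i$ are joined within $\pl O_i$ by a curve of length at most $Cd(x,x')$. Replacing by such curves the chords that a geodesic of $X$ cuts in the scatterers, we obtain
\begin{equation}\label{e:comparable}
C^{-1}d\leq d_g\leq Cd\qquad\text{on }Q\times Q.
\end{equation}

\begin{lem}\label{l:cone}
Let $P:Q\to X$ be an equivariant, locally Lipschitz map such that $P(\pl O_i)\subset O'_i$ for all $i$. Then $P$ extends to an equivariant Lipschitz map $X\to X$ such that $P(O_i)\subset O'_i$ for all $i$.
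\end{lem}

\begin{proof}
Choose $a'_i\in O_i'$ with $a'_{\gamma i}=\gamma a'_i$. For $x\in\pl O_i$, map the segment $[a_i,x]$ at constant speed onto the segment $[a'_i,P(x)]\subset O'_i$. The resulting map is equivariant and locally Lipschitz, hence Lipschitz by cocompactness.
\end{proof}

\subsection{Itineraries}
We will use that $t\mapsto d(y(t),z(t))$ is convex whenever $y$ and $z$ are constant speed geodesics of $X$.

\begin{lem}\label{l:orbit}
If $c$ is the itinerary of a periodic billiard orbit in a dispersing table, then $\ell_Q(c)=\cL_Q(c)$ is the length of this orbit.
\end{lem}

\begin{proof}
The function minimized in the definition of $\ell_Q(c)$ is convex on the convex set $O_{i_0}\times\dots\times O_{i_{p-1}}$. At the collision points of the orbit, its gradient in the $j$-th variable is the incoming velocity minus the outgoing one, which is a non-negative multiple of $-\nu$. Its derivative in any direction pointing into the product is thus non-negative, and the orbit is a minimizer. Since the orbit stays in $Q$, its length is at least $\cL_Q(c)\geq\ell_Q(c)$.
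\end{proof}

\begin{lem}\label{l:reduced}
If $\cL_g\geq\ell_{Q'}$ on reduced itineraries, then $\cL_g\geq\ell_{Q'}$ on all itineraries.
\end{lem}

\begin{proof}
Suppose that $p\geq2$ and $i_j=i_{j+1}$, and delete one of these two labels. This does not increase $\cL_g$, by the triangle inequality. It does not decrease $\ell_{Q'}$, since a vertex of a polygon may be repeated. As $\ell_{Q'}(i,i)=0$, it is enough to treat an itinerary $c$ with $i_j\neq i_{j+1}$ for all $j$. Then $c^2:=(i_0,\dots,i_p,\gamma i_1,\dots,\gamma i_p)$ is reduced, so
\[
2\cL_g(c)\geq\cL_g(c^2)\geq\ell_{Q'}(c^2).
\]
Let $y_0,\dots,y_{2p}$ realize $\ell_{Q'}(c^2)$. For $0\leq j\leq p$, let $m_j\in O'_{i_j}$ be the midpoint of $y_j$ and $\gamma^{-1}y_{j+p}$. Then $m_p=\gamma m_0$, and
\[
2d(m_j,m_{j+1})\leq d(y_j,y_{j+1})+d(y_{j+p},y_{j+p+1}).
\]
Summing over $j$ gives $\ell_{Q'}(c^2)\geq2\ell_{Q'}(c)$.
\end{proof}

\begin{rem}\label{r:double}
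The following observation is not needed in the proofs. Let $K$ be the double of $D$, and let $c$ be reduced. A curve competing for $\cL_Q(c)$ lifts to a closed curve in $K$ that changes sheet at each $x_j$. The lifts of $\pl D$ cut the universal cover of $K$ into tiles whose adjacency graph is a tree, and our curve follows a path in this tree without backtracking. Any freely homotopic curve must therefore meet the same walls in the same order. So $\cL_Q(c)$ is the least length of a closed curve in the homotopy classes obtained in this way. For $n\geq3$ the set $Q$ is simply connected, and there is only one such class, up to exchanging the sheets.
\end{rem}

\subsection{Busemann functions}
For $o\in X$ and $\xi$ in the sphere at infinity $\pl_\infty X$, let
\[
b^o_\xi(y):=\lim_{t\to\infty}\big(d(y,r(t))-t\big),
\]
where $r$ is the unit speed ray from $o$ to $\xi$. In $\R^n$ we view $\xi$ as a unit vector, and $b^o_\xi(y)=-\langle y-o,\xi\rangle$. In $\HH^n$ the Hessian of $b=b^o_\xi$ is $\mathrm{Id}-\nabla b\otimes\nabla b$. In both cases $|\nabla b^o_\xi|=1$. Let $\cB$ be the set of all functions $b^o_\xi+t$ with $t\in\R$. It does not depend on $o$. The group $\Gamma$ acts on $\cB$ by $\gamma b:=b\circ\gamma^{-1}$, \emph{through the action that preserves $Q'$}.

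Let $\sigma_o$ be the rotation invariant probability measure on $\pl_\infty X$ seen from $o$. It is independent of $o$ in $\R^n$. In $\HH^n$ we have
\begin{equation}\label{e:poisson}
d\sigma_{o'}(\xi)=e^{-(n-1)b^o_\xi(o')}\,d\sigma_o(\xi).
\end{equation}

\section{Busemann functions of a table}

Throughout this section, $Q$, $Q'$ and $g$ satisfy the assumptions of Theorem~\ref{th2}. By Lemma~\ref{l:reduced}, the inequality $\cL_g\geq\ell_{Q'}$ holds on all itineraries.

\subsection{Extension across the scatterers}
We transplant each $b\in\cB$ to a function $H(\cdot,b)$ on $Q$. When $Q=Q'$ and $g$ is the metric of $X$, the function $H(x,b)=b(x)$ has all the properties listed below. In general we define $H$ by an infimum over chains, as in Rockafellar's construction of a potential \cite{Ro}.

\begin{prop}\label{p:H}
There is a function $H:Q\times\cB\to\R$ such that:
\begin{itemize}
\item[(i)] $|H(x,b)-H(x',b)|\leq d_g(x,x')$;
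\item[(ii)] $H(x,b+t)=H(x,b)+t$ for $t\in\R$, and $H(\gamma x,\gamma b)=H(x,b)$ for $\gamma\in\Gamma$;
\item[(iii)] if $x\in\pl O_i$, then $H(x,b')-H(x,b)\leq\max_{O'_i}(b'-b)$ for all $b,b'\in\cB$;
\item[(iv)] for each $o\in X$, the function $(x,\xi)\mapsto H(x,b^o_\xi)$ is Borel and locally bounded.
\end{itemize}
\end{prop}

\begin{proof}
Fix $i_*\in I$, $x_*\in\pl O_{i_*}$ and $b_*\in\cB$. A \emph{chain ending at $(x,b)$} consists of an element $\gamma\in\Gamma$, an integer $q\geq0$, labels $i_0,\dots,i_q$, points $x_j\in\pl O_{i_j}$, and functions $b_{-1},b_0,\dots,b_q\in\cB$, such that
\[
i_0=\gamma i_*,\qquad x_0=\gamma x_*,\qquad b_{-1}=\gamma b_*,\qquad b_q=b.
\]
Its \emph{cost} is
\[
\sum_{j=0}^{q}\max_{O'_{i_j}}(b_j-b_{j-1})+\sum_{j=0}^{q-1}d_g(x_j,x_{j+1})+d_g(x_q,x).
\]
Let $H(x,b)$ be the infimum of the costs of the chains ending at $(x,b)$. We claim that
\begin{equation}\label{e:bounds}
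\min_{O'_{i_*}}(b-b_*)-d_g(x,x_*)\leq H(x,b)\leq\max_{O'_{i_*}}(b-b_*)+d_g(x,x_*).
\end{equation}
The upper bound comes from the chain with $\gamma=1$ and $q=0$.

For the lower bound, take any chain ending at $(x,b)$, and set $i_{q+1}:=i_*$ and $x_{q+1}:=x_*$. Since $i_{q+1}=\gamma^{-1}i_0$, the sequence $c=(i_0,\dots,i_{q+1})$ is an itinerary. Choose points $y_j\in O'_{i_j}$, with $y_{q+1}=\gamma^{-1}y_0$, that realize $\ell_{Q'}(c)$. As $x_{q+1}=\gamma^{-1}x_0$, we have
\begin{equation}\label{e:primal}
\sum_{j=0}^{q-1}d_g(x_j,x_{j+1})+d_g(x_q,x)\geq\cL_g(c)-d_g(x,x_*)\geq\ell_{Q'}(c)-d_g(x,x_*).
\end{equation}
On the other hand, $b_{-1}(y_0)=b_*(y_{q+1})$. Summation by parts gives
\begin{align}
\nonumber
\sum_{j=0}^{q}\max_{O'_{i_j}}(b_j-b_{j-1})
&\geq\sum_{j=0}^q\big(b_j(y_j)-b_{j-1}(y_j)\big)\\
\nonumber
&=\sum_{j=0}^q\big(b_j(y_j)-b_j(y_{j+1})\big)+(b-b_*)(y_{q+1})\\
\label{e:dual}
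&\geq-\ell_{Q'}(c)+\min_{O'_{i_*}}(b-b_*).
\end{align}
In the last step we used that each $b_j$ is $1$-Lipschitz on the whole of $X$, scatterers included. Adding \eqref{e:primal} and \eqref{e:dual} proves \eqref{e:bounds}. In particular $H$ is finite.

The point $x$ enters the cost only through $d_g(x_q,x)$, which gives (i). Replacing $b_q$ by $b_q+t$ adds $t$ to the cost, and applying an element of $\Gamma$ to a chain leaves the cost unchanged. This gives (ii). If $x\in\pl O_i$, a chain ending at $(x,b)$ can be prolonged by $i_{q+1}=i$, $x_{q+1}=x$ and $b_{q+1}=b'$. The new chain ends at $(x,b')$, and the cost has increased by $\max_{O'_i}(b'-b)$. This gives (iii). Finally, $H(x,b^o_\xi)$ is an infimum of continuous functions of $(x,\xi)$, hence upper semicontinuous, and it is locally bounded by \eqref{e:bounds}.
\end{proof}

We will use (iii) through the following reflection inequality.

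\begin{lem}\label{l:reflection}
Let $E\subset X$ be a closed half-space containing $O'_i$. Let $R$ be the reflection in the hyperplane $\pl E$, let $o\in\pl E$, and let $\pl_\infty E$ be the hemisphere of endpoints of the rays from $o$ that stay in $E$. Then
\[
H(x,b^o_\xi)\leq H(x,b^o_{R\xi}),\qquad\forall x\in\pl O_i,\ \xi\in\pl_\infty E.
\]
\end{lem}

\begin{proof}
For $y,z\in E$ we have $d(y,z)\leq d(y,Rz)$. Letting $z$ run along the ray from $o$ to $\xi$, we get
\begin{equation}\label{e:side}
b^o_\xi\leq b^o_{R\xi}\quad\text{on }E,\qquad\forall\xi\in\pl_\infty E.
\end{equation}
Hence $\max_{O'_i}(b^o_\xi-b^o_{R\xi})\leq0$, and Proposition~\ref{p:H}(iii) applies.
\end{proof}

\subsection{The averaged map}
We now define $P:Q\to X$. If $X=\R^n$, we set
\begin{equation}\label{e:steiner}
P(x):=o-n\int H(x,b^o_\xi)\,\xi\,d\sigma_o(\xi).
\end{equation}
We have $b^{o'}_\xi=b^o_\xi+\langle o'-o,\xi\rangle$, and $n\int\langle a,\xi\rangle\,\xi\,d\sigma_o=a$ for all $a\in\R^n$. By Proposition~\ref{p:H}(ii), $P$ is therefore independent of $o$.

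If $X=\HH^n$, we consider the measure and the function
\[
d\mu_x(\xi):=e^{-(n-1)H(x,b^o_\xi)}\,d\sigma_o(\xi),\qquad F_x(y):=\int b^o_\xi(y)\,d\mu_x(\xi).
\]
By \eqref{e:poisson} and Proposition~\ref{p:H}(ii), $\mu_x$ is independent of $o$, and $F_x$ depends on $o$ only through an additive constant. Let $x$ vary in a compact set. Then the density of $\mu_x$ stays between two positive constants. The positive part of $b^o_\xi(y)$ has $\sigma_o$-integral tending to infinity with $d(o,y)$, and the negative part has bounded integral by \eqref{e:poisson}. So $F_x(y)\to\infty$ as $y\to\infty$, uniformly in $x$. Moreover, the Hessian
\[
\int\big(\mathrm{Id}-\nabla b^o_\xi\otimes\nabla b^o_\xi\big)\,d\mu_x(\xi)
\]
of $F_x$ is positive definite, locally uniformly in $(x,y)$. We let $P(x)$ be the unique minimum point of $F_x$, that is, the barycenter of $\mu_x$.

In both cases $P$ is equivariant, by Proposition~\ref{p:H}(ii) and the independence of $o$. It is also locally Lipschitz. In $\R^n$ this follows from Proposition~\ref{p:H}(i) and \eqref{e:comparable}. In $\HH^n$ the same two facts show that $\nabla F_x(y)$ is locally Lipschitz in $x$, and the lower bound on the Hessian transfers this property to the zero of $\nabla F_x$.

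\begin{prop}\label{p:boundary}
For each $i\in I$ we have $P(\pl O_i)\subset O'_i$.
\end{prop}

\begin{proof}
Let $x\in\pl O_i$. The convex set $O'_i$ is the intersection of the closed half-spaces containing it. So it suffices to prove that $P(x)\in E$, with $E$, $R$ and $o$ as in Lemma~\ref{l:reflection}. The measure $\sigma_o$ is invariant under $R$.

Let $X=\R^n$, and let $e$ be the unit normal to $\pl E$ pointing into $E$. Pairing $\xi$ with $R\xi$ in \eqref{e:steiner}, we obtain
\[
\langle P(x)-o,e\rangle=n\int_{\pl_\infty E}\big(H(x,b^o_{R\xi})-H(x,b^o_\xi)\big)\langle\xi,e\rangle\,d\sigma_o(\xi)\geq0.
\]

Let $X=\HH^n$, and write $m(\xi):=e^{-(n-1)H(x,b^o_\xi)}$. By Lemma~\ref{l:reflection}, $m(\xi)\geq m(R\xi)$ on $\pl_\infty E$. Since $b^o_\xi(Ry)=b^o_{R\xi}(y)$, inequality \eqref{e:side} gives, for all $y\in E$,
\[
F_x(Ry)-F_x(y)=\int_{\pl_\infty E}\big(b^o_{R\xi}(y)-b^o_\xi(y)\big)\big(m(\xi)-m(R\xi)\big)\,d\sigma_o(\xi)\geq0.
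\]
If $P(x)$ were outside $E$, then $y=RP(x)\in E$ would be a second minimum point of $F_x$.
\end{proof}

The next estimate is that of \cite{BI10} and \cite{BCG}; we include the proof since $H$ is only Lipschitz. The hyperbolic case uses the following inequality from \cite[Appendix~B]{BCG}. If $n\geq3$ and $S$ is a positive definite symmetric $n\times n$ matrix of trace one, then
\begin{equation}\label{e:BCG}
\frac{\det S}{\det(\mathrm{Id}-S)^2}\leq\Big(\frac{n}{(n-1)^2}\Big)^n,
\end{equation}
with equality only for $S=\mathrm{Id}/n$.

\begin{prop}\label{p:jac}
At almost every $x\in Q^\circ$, the Jacobian of $P:(Q^\circ,g)\to X$ satisfies $|\Jac P(x)|\leq1$, and equality implies that $dP(x)$ is a linear isometry.
\end{prop}

\begin{proof}
Fix $o$, and write $b_\xi=b^o_\xi$ and $H_\xi=H(\cdot,b_\xi)$. By the theorems of Rademacher and Fubini, almost every $x$ has the following properties: $P$ is differentiable at $x$, and for almost every $\xi$ the function $H_\xi$ is differentiable at $x$, with $|dH_\xi(x)|_g\leq1$. At such a point we can differentiate under the integral sign, by dominated convergence.

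Let $\bar\mu:=\sigma_o$ in the Euclidean case, and $\bar\mu:=\mu_x/\mu_x(\pl_\infty X)$ in the hyperbolic case. With $y=P(x)$, define linear maps $S:T_yX\to T_yX$ and $N:T_xQ\to T_yX$ by
\[
Sa:=\int\langle\nabla b_\xi(y),a\rangle\,\nabla b_\xi(y)\,d\bar\mu,\qquad
Nw:=\int dH_\xi(x)w\;\nabla b_\xi(y)\,d\bar\mu.
\]
The map $S$ is symmetric, positive definite, and has trace one. The coordinates of $S^{-1/2}\nabla b_\xi(y)$ in an orthonormal basis form an orthonormal family in $L^2(\bar\mu)$. Bessel's inequality therefore gives
\[
|S^{-1/2}Nw|^2\leq\int|dH_\xi(x)w|^2\,d\bar\mu.
\]
Summing over a $g$-orthonormal basis, we see that $S^{-1/2}N$ has Hilbert--Schmidt norm at most one. By the inequality of arithmetic and geometric means,
\begin{equation}\label{e:amgm}
|\det(S^{-1/2}N)|\leq n^{-n/2},
\end{equation}
and equality implies that $\sqrt n\,S^{-1/2}N$ is an isometry.

In $\R^n$ we have $\nabla b_\xi=-\xi$ and $S=\mathrm{Id}/n$. So $dP(x)=nN=\sqrt n\,S^{-1/2}N$, and the claim follows. In $\HH^n$, differentiating the identity $\int\nabla b_\xi(P(x))\,d\mu_x=0$ gives
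\[
(\mathrm{Id}-S)\,dP(x)=(n-1)N.
\]
By \eqref{e:amgm} and \eqref{e:BCG},
\[
|\Jac P(x)|^2\leq\frac{(n-1)^{2n}}{n^n}\,\frac{\det S}{\det(\mathrm{Id}-S)^2}\leq1.
\]
If equality holds, then $S=\mathrm{Id}/n$, and again $dP(x)=\sqrt n\,S^{-1/2}N$ is an isometry.
\end{proof}

\section{Volume comparison and length rigidity}

\subsection{The volume inequality: proof of Theorem~\ref{th2}}
We recall two facts on a Lipschitz map $P:N_1\to N_2$ between connected oriented Riemannian manifolds of the same dimension. First, if both manifolds are closed, then
\begin{equation}\label{e:degree}
\int_{P^{-1}(B)}\Jac P=\deg(P)\Vol(B)
\end{equation}
for each Borel set $B\subset N_2$, where $\Jac P$ is the signed Jacobian \cite[4.1.26]{Fe}. Second, if $dP$ is an orientation preserving linear isometry almost everywhere, then $P$ is a smooth local isometry. This is Reshetnyak's theorem, in the Riemannian form of \cite{KMS}.

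\begin{proof}[Proof of Theorem~\ref{th2}]
By Proposition~\ref{p:boundary} and Lemma~\ref{l:cone}, $P$ extends to an equivariant Lipschitz map of $X$ that sends each $O_i$ into $O'_i$. It descends to a map $\bar P:N_1\to N_2$ between the closed manifolds containing $D$ and $D'$. These manifolds are aspherical, and $\bar P$ induces an isomorphism of their fundamental groups. Thus $\bar P$ is a homotopy equivalence, and we orient $N_2$ so that it has degree one.

Since scatterers go into scatterers, the open set $U:=\bar P^{-1}(D'^\circ)$ is contained in $D^\circ$. Formula \eqref{e:degree} and Proposition~\ref{p:jac} give
\[
\Vol(D')=\int_U\Jac\bar P\;d\mathrm{vol}_g\leq\Vol(U,g)\leq\Vol(D,g).
\]

Assume that equality holds. Then $U$ has full measure in $D$, and $\Jac\bar P=1$ almost everywhere on $D$. By Proposition~\ref{p:jac} and Reshetnyak's theorem, $\bar P$ is an orientation preserving local isometry on $(D^\circ,g)$. As $U$ is dense in $D$, we have $\bar P(D)\subset D'$. The set $\bar P(D^\circ)$ is open, so it lies in $D'^\circ$. Each point of $D'^\circ$ has all its preimages in $D^\circ$, and each of them has local degree $+1$. Hence there is exactly one preimage. So $\bar P$ is an isometry of $(D^\circ,g)$ onto $D'^\circ$, and by equivariance $P$ is an isometry of $(Q^\circ,g)$ onto $Q'^\circ$. Finally, $P(\pl O_i)\subset O'_i\cap Q'=\pl O'_i$.
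\end{proof}

\subsection{Determination of the scatterers: proof of Theorem~\ref{th1}}

\begin{proof}[Proof of Theorem~\ref{th1}]
Under either assumption, we have both $\cL_Q\geq\ell_{Q'}$ and $\cL_{Q'}\geq\ell_Q$ on reduced itineraries. Applying Theorem~\ref{th2} twice, with $g$ the metric of $X$, we get $\Vol(D)=\Vol(D')$. The equality case then provides an equivariant isometry $P:Q^\circ\to Q'^\circ$. Since $Q^\circ$ is connected and $X$ is a simply connected space form, $P$ is the restriction of an isometry $\Psi$ of $X$, which is equivariant as well. We have $\Psi(Q^\circ)=Q'^\circ$, so $\Psi$ sends each scatterer of $Q$ onto a scatterer of $Q'$. The inclusion $\Psi(\pl O_i)\subset\pl O'_i$ shows that $\Psi(O_i)=O'_i$.
\end{proof}

\section{Conjugacy rigidity}

In this section $Q$ and $Q'$ are dispersing, and $\phi$, $u$ satisfy \eqref{e:conj}. We show that the conjugacy, which is given only along transversal trajectories, also transports the glancing and the gliding ones.

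\subsection{The Liouville form}
Let $\pi:M\to\pl Q$ be the base projection, and let $\lambda$ be the $1$-form on $M$ given by $\lambda_{(x,v)}=\langle v,d\pi(\cdot)\rangle$. A reflection preserves the tangential part of the velocity, so the first variation formula gives
\begin{equation}\label{e:exact}
T^*\lambda-\lambda=d\tau\qquad\text{on }M_\reg.
\end{equation}
The form $d\lambda$ is symplectic on $M^\circ$. The set $M_\reg$ has full measure, and $T$ preserves the finite measure $|(d\lambda)^{n-1}|$ on $M/\Gamma$.

\begin{lem}\label{l:form}
We have $\phi^*\lambda'=\lambda+du$ almost everywhere on $M$.
\end{lem}

\begin{proof}
The measurable $1$-form $\alpha:=\phi^*\lambda'-\lambda-du$ is $\Gamma$-invariant. By \eqref{e:conj} and \eqref{e:exact}, it satisfies $T^*\alpha=\alpha$ almost everywhere. Hence the vector field $Y$ defined by $\alpha=d\lambda(Y,\cdot)$ satisfies $dT\,Y=Y\circ T$.

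We show that $Y=0$ by means of the usual monotone quadratic form; see \cite{Wo}. For a tangent vector $\zeta$ to $M^\circ$, let $\delta x=d\pi(\zeta)$, let $\delta v$ be the covariant variation of $v$, and set $q(\zeta):=\langle\delta x,\delta v\rangle$. Let $J$ be the Jacobi field with initial data $(\delta x,\delta v)$ along the next free flight. Then $J'$ is orthogonal to the flight, and $\langle J,J'\rangle'\geq|J'|^2$ since the curvature is non-positive.

Let $x_1$ be the next collision point, and let $v^-$ and $v^+$ be the velocities before and after the collision. As $\delta x_1-J(\tau)$ is parallel to $v^-$, we have $\langle\delta x_1,\delta v^-\rangle=\langle J,J'\rangle(\tau)$. Differentiating $v^+-v^-=2\langle v^+,\nu\rangle\nu$ and pairing with $\delta x_1\in T\pl Q$, we obtain
\[
q(dT\zeta)-q(\zeta)\geq\int_0^\tau|J'|^2\,dt+2\langle v^+,\nu\rangle\,\langle\nabla_{\delta x_1}\nu,\delta x_1\rangle.
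\]
Both terms on the right are non-negative. If they vanish, then $\delta v^-=0$ and $\delta x_1=0$, so $dT\zeta=0$. Thus $q(dT\zeta)>q(\zeta)$ whenever $\zeta\neq0$.

The bounded function $f:=\arctan q(Y)$ on $M/\Gamma$ therefore satisfies $f\circ T\geq f$, with strict inequality where $Y\neq0$. Since $f\circ T$ and $f$ have the same integral, $Y=0$ almost everywhere.
\end{proof}

\subsection{Gliding arcs and glancing segments}
The boundary $\pl M$ is the unit tangent bundle of $\pl Q$, and $\lambda$ restricts to its canonical contact form. The Reeb field $Z$ of this form is of class $C^1$. It generates the geodesic flow $\psi_s$ of $\pl Q$, whose orbits project to the gliding arcs.

\begin{lem}\label{l:gliding}
For $z\in\pl M$ and $s\in\R$, set $\theta_z(s):=s+u(\psi_sz)-u(z)$. Then $\theta_z$ is increasing, and
\begin{equation}\label{e:gliding}
\phi(\psi_sz)=\psi'_{\theta_z(s)}(\phi(z)).
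\end{equation}
\end{lem}

\begin{proof}
The homeomorphism $\phi$ maps $\pl M$ onto $\pl M'$. Consider the collar
\[
\iota_t:\pl M\to M,\qquad\iota_t(x,v):=(x,\cos t\;v+\sin t\;\nu(x)),\qquad 0\leq t\leq1.
\]
By Lemma~\ref{l:form} and Fubini's theorem, for almost every $t$ we have
\[
(\phi\circ\iota_t)^*\lambda'=\iota_t^*\lambda+d(u\circ\iota_t)
\]
almost everywhere on $\pl M$. As $t\to0$, the maps $\phi\circ\iota_t$ and $u\circ\iota_t$ converge uniformly, with bounded Lipschitz constants. In local charts their differentials thus converge weakly-$*$ in $L^\infty$, while the coefficients of $\lambda'$ along $\phi\circ\iota_t$ converge uniformly. We conclude that $\phi^*\lambda'=\lambda+du$ almost everywhere on $\pl M$.

Exterior differentiation commutes with Lipschitz pull-backs, so $\phi^*d\lambda'=d\lambda$ almost everywhere on $\pl M$. The differential of $\phi|_{\pl M}$ is invertible almost everywhere, and there it maps $\ker d\lambda=\R Z$ to $\ker d\lambda'=\R Z'$. Evaluating $\lambda'$ on $d\phi(Z)$, we find
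\[
d\phi(Z)=(1+Zu)\,Z'\circ\phi\qquad\text{almost everywhere on }\pl M.
\]
By Fubini's theorem in flow boxes, for almost every $z$ the locally Lipschitz curve $s\mapsto\psi'_{-\theta_z(s)}(\phi(\psi_sz))$ has zero derivative almost everywhere. This proves \eqref{e:gliding} for almost every $z$, and then for every $z$ by continuity.

Since $\phi$ is injective and $Z$ does not vanish, \eqref{e:gliding} shows that the continuous function $\theta_z$ is locally injective. It is therefore monotone, and it is increasing because $u$ is bounded.
\end{proof}

A \emph{free segment} is a non-constant geodesic segment of $X$ whose endpoints are in $\pl Q$ and whose interior is in $Q^\circ$. By convexity, it joins two different scatterers. It may be tangent to $\pl Q$ at either end. Its \emph{departure} is the point of $M$ given by its initial velocity, and its \emph{arrival} is the point of $M$ given by the reflection of its final velocity. The next lemma plays the role of the approximation of glancing geodesics in \cite[Section~6.2]{GMT}.

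\begin{lem}\label{l:glancing}
Let $z$ and $w$ be the departure and the arrival of a free segment of length $t$. Then $\pi(\phi(z))$ and $\pi(\phi(w))$ are joined by a geodesic segment contained in $Q'$, of length $t+u(w)-u(z)$.
\end{lem}

\begin{proof}
Let $[x,y]$ be the segment, with $x\in\pl O_i$ and $y\in\pl O_j$. Choose $x_k\in O_i^\circ$ and $y_k\in O_j^\circ$ converging to $x$ and $y$. A geodesic through an interior point of a convex body crosses its boundary transversally. So $[x_k,y_k]$ leaves $O_i$ and enters $O_j$ transversally. The two crossing points converge to $x$ and $y$, because $[x,y]\cap O_i=\{x\}$ and $[x,y]\cap O_j=\{y\}$. For large $k$, the segment $[x_k,y_k]$ meets no other scatterer.

We thus obtain points $z_k\in M_\reg$ with $z_k\to z$, $Tz_k\to w$ and $\tau(z_k)\to t$. By \eqref{e:conj}, the points $\pi(\phi(z_k))$ and $\pi(\phi(Tz_k))$ are joined by a segment in $Q'$ of length $\tau(z_k)+u(Tz_k)-u(z_k)$. We let $k\to\infty$, using that $Q'$ is closed.
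\end{proof}

\subsection{Determination of the enriched spectrum: proof of Theorem~\ref{th3}}
We first describe the curves that realize $\cL_Q$.

\begin{lem}\label{l:structure}
Let $c$ be a reduced itinerary, with associated element $\gamma$. There is a curve in $Q$, periodic under $\gamma$, that meets $\pl O_{i_0},\dots,\pl O_{i_p}$ in this order and has length $\cL_Q(c)$ per period, with the following structure. Each period consists of finitely many free segments, alternating with geodesic arcs of $\pl Q$ that may be reduced to points. If $w$ is the arrival of one segment, $z$ is the departure of the next one, and $s$ is the length of the arc between them, then either $s=0$ and $z=w$, or $w\in\pl M$ and $z=\psi_sw$.
\end{lem}

\begin{proof}
Take points $x_j$ realizing $\cL_Q(c)$, and join consecutive ones by shortest paths in $Q$. Extend the result periodically to a unit speed curve $\beta:\R\to Q$. Call \emph{marked} the times corresponding to the $x_j$ and their translates.

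On each component of $\beta^{-1}(Q^\circ)$ the curve is the interior of a free segment. The lengths of free segments are bounded below, so there are finitely many in a period. Each remaining time interval is mapped into a single $\pl O_i$. It contains at most one marked time, since $c$ is reduced. Away from this time, $\beta$ is locally shortest in $\pl O_i$, hence a geodesic of $\pl O_i$. In particular, $\beta$ has one-sided velocities $v^-$ and $v^+$ at every time.

Let $x=\beta(t)\in\pl Q$ and $a\in T_x\pl Q$. Choose points $x_\eps\in\pl Q$ with $x_\eps=x+\eps a+o(\eps)$ in normal coordinates at $x$. In each period, replace $\beta|_{[t-\eps,t+\eps]}$ by two shortest paths meeting at $x_\eps$. For small $\eps$ the new curve still competes for $\cL_Q(c)$. Since $\pl Q$ is $C^1$, the ratio $d_Q/d$ tends to one for pairs of points tending to $x$. Minimality therefore gives
\[
2\leq|v^-+a|+|v^+-a|,\qquad\forall a\in T_x\pl Q.
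\]
Differentiating at $a=0$, we see that $v^-$ and $v^+$ have the same tangential part. As $\langle v^-,\nu\rangle\leq0\leq\langle v^+,\nu\rangle$, the vector $v^+$ is the reflection of $v^-$. If the arc at $x$ is a point, this says that $z=w$. Otherwise one of $v^\pm$ is tangent to $\pl Q$, so $v^+=v^-$. The arc is then an unbroken geodesic of $\pl Q$, tangent to both adjacent segments.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
Let $c$ be reduced, and consider the curve of Lemma~\ref{l:structure}. Denote the free segments in one period by the indices $1\leq k\leq m$. The $k$-th segment has departure $z_k$, arrival $w_k$ and length $t_k$. It is followed by an arc of length $s_k\geq0$ from $w_k$ to $z_{k+1}$, and $z_{m+1}=\gamma z_1$.

By Lemma~\ref{l:glancing}, the points $\pi(\phi(z_k))$ and $\pi(\phi(w_k))$ are joined in $Q'$ by a segment of length $t_k+u(w_k)-u(z_k)$. By Lemma~\ref{l:gliding}, the points $\pi(\phi(w_k))$ and $\pi(\phi(z_{k+1}))$ are joined in $\pl Q'$ by an arc of length $s_k+u(z_{k+1})-u(w_k)\geq 0$; this is trivially true if $s_k=0$. These pieces form a curve in $Q'$ that is periodic under $\gamma$ and meets $\pl O'_{i_0},\dots,\pl O'_{i_p}$ in this order. Since $u$ is $\Gamma$-invariant, its contributions cancel over a period. Hence
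\[
\cL_{Q'}(c)\leq\sum_{k=1}^m(t_k+s_k)=\cL_Q(c).
\]
The pair $(\phi^{-1},-u\circ\phi^{-1})$ is a bi-Lipschitz conjugacy in the opposite direction, and gives the reverse inequality. So $\cL_Q=\cL_{Q'}$ on reduced itineraries, and Theorem~\ref{th1} applies.
\end{proof}

\end{document}
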